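\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode,breaklinks=true,colorlinks=true]{hyperref}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\LE}{\mathbf{LE}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\pd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
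\newcommand{\Om}{\Omega}

\begin{document}
\title{Blow-up of local energy solutions to the Navier-Stokes equations and the optimal growth condition at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three dimensional Navier-Stokes equations are known to have global weak solutions when the initial energy in the ball $B_R$ is $o(R^2)$, and local ones when it is $O(R^2)$. We show that both conditions are optimal, in a class of solutions containing those of the existence theory. In dimensions two and three we construct smooth data, with $\sup_{R\ge1}R^{-2}\int_{B_R}|u_0|^2$ arbitrarily small, whose solution is classical and unique in this class until a finite time at which it ceases to be locally square integrable. There is no force, and the pressure is given by the usual formula. This answers a question left open by Basson negatively within that class. If any faster growth of the data is allowed, even local existence fails. The energy is carried in from infinity by vortex rings, which we follow over the full viscous time scale at arbitrarily high Reynolds number.
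\end{abstract}

\section{Introduction}\label{sec.intro}

Let $d\in\{2,3\}$. The velocity $u$ and pressure $p$ of an unforced incompressible fluid of unit viscosity filling $\R^d$ obey the Navier-Stokes equations
\begin{equation}\label{eq.NSE}
\pd_tu-\Delta u+u\cdot\nb u+\nb p=0,\qquad \nb\cdot u=0 .
\end{equation}
We consider the Cauchy problem for divergence free data $u_0$ of infinite energy. Our question is how much energy can be placed far from the origin before this problem ceases to have a weak solution.

For $u_0\in L^2$, Leray \cite{leray} obtained a global weak solution satisfying
\begin{equation}\label{ineq.energy}
\|u(t)\|_{L^2}^2+2\int_0^t\|\nb u\|_{L^2}^2\,ds\le\|u_0\|_{L^2}^2\qquad\text{for all }t .
\end{equation}
Weakly continuous solutions with this property are called \emph{Leray-Hopf solutions}. Lemari\'e-Rieusset \cite{LR} replaced \eqref{ineq.energy} by the local energy inequality of \cite{CKN}. He constructed local solutions for data in $L^2_\uloc(\R^3)$, and global ones when the energy in unit balls tends to zero at infinity; see also \cite{KiSe,KwTs}. We use the following form of his notion of solution, which follows \cite{BK,BKT}. Throughout, $B_R=B_R(0)$.

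\begin{definition}[Local energy solutions]\label{def.les}
Let $0<T<\infty$ and let $u_0\in L^2_\loc(\R^d)$ be divergence free. We call $u$ a local energy solution on $[0,T]$ with data $u_0$ if:
\begin{enumerate}
\item for every $R>0$,
\[
\cE_R(u;T):=\sup_{0\le t\le T}\int_{B_R}|u(t)|^2\,dx+\int_0^T\!\!\int_{B_R}|\nb u|^2\,dx\,dt<\infty,
\]
\item $u$ is weakly continuous from $[0,T]$ to $L^2_\loc$, and $u(t)\to u_0$ in $L^2_\loc$ as $t\to0$,
\item $(u,p)$ solves \eqref{eq.NSE} in distributions for some $p\in L^{3/2}_\loc(\R^d\times[0,T])$,
\item for every $R>0$ there is a function $c_R(t)$ such that, in $B_{2R}\times(0,T)$,
\begin{equation}\label{eq.pressure}
p=(-\Delta)^{-1}\pd_i\pd_j(u_iu_j1_{B_{4R}})+\int_{|y|\ge4R}\big(K_{ij}(x-y)-K_{ij}(y)\big)u_iu_j(y,t)\,dy+c_R(t),
\end{equation}
where $K_{ij}=\pd_i\pd_j\Phi$ and $\Phi$ is the fundamental solution of $-\Delta$,
\item for all non-negative $\varphi\in C_c^\infty(\R^d\times(0,T))$,
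\begin{equation}\label{ineq.lei}
2\iint|\nb u|^2\varphi\le\iint|u|^2(\pd_t\varphi+\Delta\varphi)+\iint(|u|^2+2p)\,u\cdot\nb\varphi .
\end{equation}
\end{enumerate}
\end{definition}

Formula \eqref{eq.pressure} excludes flows such as $u=f(t)$, $p=-f'(t)\cdot x$, which are driven from infinity and can be made to blow up at will.

Much of the later work in three dimensions stops at one scaling. Let $M$ be the space with norm
\[
\|u_0\|_M^2=\sup_{R\ge1}\frac1{R^2}\int_{B_R}|u_0|^2\,dx,
\]
and let $\mathring M$ be the subspace on which this ratio tends to zero as $R\to\infty$. Bradshaw and Tsai \cite{BT1} constructed global solutions when the ratio tends to zero uniformly in the center of the ball. In \cite{BT2} they used the Wiener amalgam spaces $E^2_q$ to locate the scalings at which properties of Leray's solutions may be lost. Their long time bounds stop at $q=6$, which is the scaling of $M$. Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FDLR} obtained global solutions in $L^2((1+|x|)^{-\gamma}dx)$ for $0<\gamma\le2$. The most general results of this kind are the following.
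\begin{itemize}
\item If $u_0\in\mathring M$, there is a global solution (Bradshaw, Kukavica and Tsai \cite{BKT}; see also \cite{FDJ}).
\item If $u_0\in M$, there is a solution up to time $T=c\min(1,\|u_0\|_M^{-4})$ (Fern\'andez-Dalgo and Jarr\'in \cite{FDJ}; Balakrishna, Kukavica and O\.za\'nski \cite{BKO}; see also \cite{BK}).
\end{itemize}
In both cases $\sup_{R\ge1}R^{-2}\cE_R(u;T)<\infty$. The global results in the intermediate spaces of \cite{BCT} also stay within $\mathring M$.

The space $M$ goes back to Basson \cite{Basson}, who proved local existence in it for $d=2$. In that case $M$ contains $L^2_\uloc$, where solutions are global. As recorded in \cite{BKT,FDJ}, he left global existence in $M$ open, and the question arises in both dimensions. More broadly, it has not been known whether the rate $R^2$ is a feature of \eqref{eq.NSE} or only of the estimate used for the cubic term in \eqref{ineq.lei}. We show that it is a feature of the equations.

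As for the heat equation, we work with solutions of restricted growth. We allow a little more than the existence theory provides. Let
\[
\|u\|_{\LE(T)}^2=\sup_{R\ge2}\frac{\cE_R(u;T)}{R^2\sqrt{\log R}},
\]
and let $\cN(u_0;T)$ be the set of local energy solutions on $[0,T]$ with data $u_0$ and $\|u\|_{\LE(T)}<\infty$. No symmetry or regularity is required of its elements.

\begin{theorem}[Blow-up in $M$]\label{thm.blowup}
Let $d\in\{2,3\}$ and $T_*>0$. There are a divergence free $u_0\in C^\infty(\R^d)$ with
\[
\|u_0\|_M^2\le C\,T_*^{(d-4)/2}
\]
and a continuous vector field $u$ on $\R^d\times[0,T_*)$ with the following properties.
\begin{enumerate}
\item For $0<t<T_*$, $u$ is a classical solution of \eqref{eq.NSE} and is smooth in $x$.
\item For every $0<T<T_*$ we have $\cN(u_0;T)=\{u\}$ and $\sup_{R\ge1}R^{-2}\cE_R(u;T)<\infty$.
\item For $R_*=C\sqrt{T_*}$,
\[
\int_0^{T_*}\!\!\int_{B_{R_*}}|u|^2\,dx\,dt=\infty .
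\]
\end{enumerate}
In particular, $\cN(u_0;T)=\emptyset$ for $T\ge T_*$. The constant $C$ is universal.
\end{theorem}

Thus global existence fails for arbitrarily small data in $M$, even in the plane. For $d=3$ the existence time $\|u_0\|_M^{-4}$ of large data has the correct order. The singularity is stronger than a loss of regularity: $u\otimes u$ is not locally integrable up to $T_*$, so $u$ has no continuation past $T_*$ even as a distributional solution.

Outside $M$ the breakdown can be immediate.

\begin{theorem}[Non-existence beyond $M$]\label{thm.nonexistence}
Let $d\in\{2,3\}$, and let $w:[0,\infty)\to(0,\infty)$ be non-increasing with $R^2w(R)\to0$ as $R\to\infty$. There is a divergence free $u_0\in C^\infty(\R^d)$ with
\[
\int_{\R^d}|u_0|^2w(|x|)\,dx\le1
\]
such that $\cN(u_0;T)=\emptyset$ for every $T>0$. Moreover, there are global smooth finite energy solutions $U^n$ with $U^n(0)\to u_0$ in $L^2(w(|x|)dx)$ such that, for a universal $\rho$ and every $T>0$,
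\[
\lim_{n\to\infty}\int_0^T\!\!\int_{B_\rho}|U^n|^2\,dx\,dt=\infty .
\]
\end{theorem}

For $w(R)=(1+R)^{-2}\log^{-a}(2+R)$ with $0<a\le\frac12$, a solution in the weighted energy class has finite $\LE(T)$ norm. Hence the theorem of \cite{FDLR} is false for these weights, even locally in time. The last assertion of Theorem \ref{thm.nonexistence} does not refer to any class of weak solutions. It shows that for $\gamma>2$ the local energy admits no a priori bound in terms of the $L^2((1+|x|)^{-\gamma}dx)$ norm of the data.

Combined with the results quoted above, the constructions determine exactly which growth conditions imply existence.

\begin{corollary}[Optimal growth condition]\label{cor.optimal}
Let $d=3$ and let $g:[1,\infty)\to[1,\infty)$ be non-decreasing. Consider the divergence free fields $u_0$ with $\int_{B_R}|u_0|^2\,dx=O(g(R))$.
\begin{enumerate}
\item All of them satisfy $\cN(u_0;T)\ne\emptyset$ for every $T>0$ if and only if $g(R)=o(R^2)$.
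\item Each of them satisfies $\cN(u_0;T)\ne\emptyset$ for some $T>0$ if and only if $g(R)=O(R^2)$.
\end{enumerate}
\end{corollary}

The uniqueness and non-existence statements rest on the fact that solutions in our class receive no energy from infinity except through their data. See \cite{Jarrin} for a related result in local Morrey spaces.

\begin{theorem}[Finite energy data]\label{thm.finite}
If $u_0\in L^2(\R^d)$ and $u\in\cN(u_0;T)$, then $u$ is a Leray-Hopf solution on $[0,T]$.
\end{theorem}

Let us say what is not proved. Our data do not belong to $L^2_\uloc$, and global existence in $L^2_\uloc(\R^3)$ remains open. Theorem \ref{thm.nonexistence} shows only that it cannot follow from a priori bounds in a radially weighted space containing $L^2_\uloc$. We do not exclude solutions with $\|u\|_{\LE(T)}=\infty$. Our results also have no bearing on the regularity of finite energy flows. The recent blow-up with a smooth force, due to OpenAI (see \cite{LeiRen}), is of a different kind, since there the energy stays bounded.

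\medskip
The mechanism is as follows. A vortex ring (a vortex dipole if $d=2$) of unit size and speed $\Ga$ has energy of order $\Ga^2$. Viscosity should need a time of order one to destroy it, and in that time it travels a distance of order $\Ga$. So energy $R^2$ placed at distance $R$ can reach the origin in unit time. We superpose a very sparse sequence of rings whose arrival times accumulate at $T_*$, or at $0$.

To do this we must follow a ring for about $\Ga$ turnover times, with $\Ga\to\infty$, and show that nothing runs ahead of it. We choose a ring which almost maximizes the energy for given impulse and given maximum of the relative vorticity. These constraints survive viscosity, and the relative loss of energy is $O(t)$ uniformly in $\Ga$. This keeps the ring concentrated. A virial identity then gives its speed, and the maximum principle shows that the earlier rings are essentially undisturbed until it arrives.

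Several of these tools come from the theory of the Euler equations. The variational principle is the one behind the stability of Hill's vortex \cite{FT,Choi}; see \cite{ACJ,AW} for related scale invariant energy inequalities. The position of a stable ring or dipole is tracked in a similar spirit in \cite{CJ,AJY}, and our virial identity is a localized form of Lamb's formula \cite{Lamb} for the center of impulse. For thin viscous rings, Gallay and \v Sver\'ak \cite{GS2} give a much finer description on a shorter time scale.

\medskip
Section \ref{sec.unique} contains the proof of Theorem \ref{thm.finite} and a stability lemma. Almost maximal rings are analyzed in Section \ref{sec.static}, and their viscous evolution in Section \ref{sec.dynamic}. Theorems \ref{thm.blowup} and \ref{thm.nonexistence} and Corollary \ref{cor.optimal} are proved in Section \ref{sec.proofs}.

\section{Uniqueness and stability for some local energy solutions}\label{sec.unique}

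Fix a smooth, radial, non-increasing $\phi$ with $1_{B_1}\le\phi\le1_{B_2}$, and let $\phi_R=\phi(\cdot/R)$. For a local energy solution $u$ and $J=[a,b]\subset[0,T]$ with $a<b$, let
\[
\al_R(J)=\sup_{t\in J}\bigg(\int|u(t)|^2\phi_R\,dx+2\int_a^t\!\!\int|\nb u|^2\phi_R\,dx\,ds\bigg).
\]
We also let $\al_R(a-)=\limsup_{s\uparrow a}\int|u(s)|^2\phi_R\,dx$ if $a>0$, and $\al_R(0-)=\int|u_0|^2\phi_R\,dx$. The first lemma is the usual local energy estimate. It is important that the first term on the right has coefficient one.

\begin{lemma}\label{lem.flux}
Let $R\ge2$, $|J|\le1$ and $F_R=\sup_{t\in J}\int_{|y|\ge4R}|u|^2|y|^{-d-1}\,dy$. Then
\[
\al_R(J)\le\al_R(a-)+C\Big(R^{-2}\al_{8R}(J)+|J|^{1/4}R^{-1}\al_{8R}(J)^{3/2}+R^{d/2}F_R\,\al_{8R}(J)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{ineq.lei} and weak continuity, for almost every $s$ and all $t\in(s,T]$,
\begin{equation}\label{ineq.lei2}
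\begin{split}
&\int|u(t)|^2\phi_R+2\int_s^t\!\!\int|\nb u|^2\phi_R\\
&\qquad\le\int|u(s)|^2\phi_R+\int_s^t\!\!\int\Big(|u|^2\Delta\phi_R+(|u|^2+2p-2c_R)\,u\cdot\nb\phi_R\Big).
\end{split}
\end{equation}
We let $s\uparrow a$, or $s\downarrow0$ if $a=0$. The term with $\Delta\phi_R$ is at most $CR^{-2}\al_{8R}(J)$. The embedding $H^1(B_{4R})\subset L^6(B_{4R})$ has a constant independent of $R\ge2$. Hence
\[
\int_J\int_{B_{4R}}|u|^3\le C\int_J\|u\|_{L^2(B_{4R})}^{3/2}\|u\|_{H^1(B_{4R})}^{3/2}\,dt\le C|J|^{1/4}\al_{8R}(J)^{3/2}.
\]
This controls the cubic term and, by the Calder\'on-Zygmund inequality, the contribution of the first term in \eqref{eq.pressure}. The integral in \eqref{eq.pressure} is bounded by $CRF_R$ on $B_{2R}$, so it contributes at most $CF_R\sup_J\|u\|_{L^1(B_{2R})}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.finite}]
Let $A=1+\|u\|_{\LE(T)}^2$. For all $J$ and $R\ge2$,
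\begin{equation}\label{ineq.class}
\al_R(J)\le CAR^2\sqrt{\log R},\qquad F_R\le CAR^{1-d}\sqrt{\log R}.
\end{equation}
We claim that there is $\tau=\tau(A)\in(0,1]$ such that, if $J=[a,b]$ has length at most $\tau$ and $E_a:=\sup_R\al_R(a-)<\infty$, then
\begin{equation}\label{ineq.claim}
\sup_R\al_R(J)\le E_a .
\end{equation}
If \eqref{ineq.energy} holds on $[0,a]$, then $E_a\le\|u_0\|_{L^2}^2-2\int_0^a\|\nb u\|_{L^2}^2$, and \eqref{ineq.claim} extends \eqref{ineq.energy} to $[0,b]$. So the theorem follows from the claim in finitely many steps.

Let $N$ be a large integer, and divide $J$ into consecutive intervals $J_1,\dots,J_N$ of equal length. Put $\al_{k,j}=\al_{8^k}(J_j)$ and $\al_{k,0}=E_a$. For $N\le k<3N$, \eqref{ineq.class} gives
\[
|J_j|^{1/4}8^{-k}\al_{k+1,j}^{1/2}\le C\tau^{1/4}A^{1/2},\qquad 8^{kd/2}F_{8^k}\le CA\sqrt N .
\]
Let $\theta=2^{-10}$. If $\tau$ is small in terms of $A$ and $N$ is large, Lemma \ref{lem.flux} and Young's inequality give
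\[
\al_{k,j}\le\al_{k,j-1}+\theta\al_{k+1,j}+C_1A^2N,\qquad N\le k<3N,\quad1\le j\le N .
\]
Also $\al_{3N,j}\le B:=CA\,2^{18N}\sqrt N$ for $j\ge1$. By induction, upward in $j$ and downward in $k$,
\[
\al_{k,j}\le3^j(E_a+C_1A^2N)+2^j(2\theta)^{3N-k}B .
\]
From now on constants may depend on $A$ and $E_a$. Since $(2\theta)^{2N}=2^{-18N}$, we obtain
\[
\al_{8^N}(J)\le\sum_{j=1}^N\al_{N,j}\le CN^23^N\le C8^N .
\]
Thus $\al_R(J)\le CR$ for all $R\ge2$, and consequently $F_R\le CR^{-d}$. Lemma \ref{lem.flux}, applied on the whole of $J$, now reads
\[
\al_R(J)\le E_a+CR^{-1/2}+CR^{-1}\al_{8R}(J)^{3/2}.
\]
One application gives $\al_R(J)\le CR^{1/2}$, and a second gives $\al_R(J)\le E_a+CR^{-1/4}$. As $\al_R(J)$ is non-decreasing in $R$, this proves \eqref{ineq.claim}.
\end{proof}

The next lemma is standard; compare \cite{KiSe,BKT}.

\begin{lemma}\label{lem.compact}
Let $u^n$ be local energy solutions on $[0,T]$ with $\sup_n\|u^n\|_{\LE(T)}<\infty$ and $u^n(0)\to u_0$ in $L^2_\loc$. Then a subsequence converges in $L^3_\loc(\R^d\times[0,T])$ to an element of $\cN(u_0;T)$.
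\end{lemma}

\begin{proof}
Normalize the pressures by $\int_{B_1}p^n\,dx=0$. On each cylinder $B_R\times(0,T)$, $u^n$ is bounded in $L^{10/3}$. By \eqref{eq.pressure} and \eqref{ineq.class}, $p^n$ is bounded in $L^{5/3}$. So $\pd_tu^n$ is bounded in $L^{5/3}(0,T;W^{-1,5/3}(B_R))$. By the Aubin-Lions and Arzel\`a-Ascoli theorems, a subsequence converges to some $u$ in $L^3_\loc$, and weakly in $L^2_\loc$ uniformly in $t$.

By \eqref{ineq.class}, the part $|y|>L$ of the integral in \eqref{eq.pressure} tends to zero as $L\to\infty$, uniformly in $n$. Hence $p^n$ converges in $L^{3/2}_\loc$, and \eqref{eq.NSE}, \eqref{eq.pressure}, \eqref{ineq.lei} and the bound in $\LE(T)$ pass to the limit. Finally, \eqref{ineq.lei2} for $u^n$ with $s=0$ and H\"older's inequality give, in the limit, $\int|u(t)|^2\phi_R\le\int|u_0|^2\phi_R+C_Rt^{1/10}$. With weak continuity this shows that $u(t)\to u_0$ in $L^2_\loc$.
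\end{proof}

\begin{lemma}[Stability]\label{lem.stability}
Let $V$ be a bounded Leray-Hopf solution on $[0,T]$, and let $A,\e>0$. For all sufficiently small $\de>0$, every local energy solution $u$ on $[0,T]$ with
\[
\|u\|_{\LE(T)}\le A\quad\text{and}\quad\|u(0)-V(0)\|_{L^2(B_{1/\de})}\le\de
\]
satisfies $\|u-V\|_{L^2(B_{1/\e}\times(0,T))}\le\e$.
\end{lemma}

\begin{proof}
Otherwise Lemma \ref{lem.compact} produces $u\in\cN(V(0);T)$ with $u\ne V$. By Theorem \ref{thm.finite}, $u$ is a Leray-Hopf solution. This contradicts weak-strong uniqueness \cite{leray,LR}.
\end{proof}

\section{Vortex rings with almost maximal energy}\label{sec.static}

Write $x=(x',z)\in\R^{d-1}\times\R$, $r=|x'|$, $e_r=x'/r$ and $e_d=(0,1)$. Let $\cX$ be the space of bounded measurable functions $\eta=\eta(r,z)$ which decay faster than any power of $|x|$. All integrals and norms are taken over $\R^d$ unless stated otherwise. For $\eta\in\cX$ let
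\[
\om=r^{d-2}\eta,\qquad\Om=\om e_r,\qquad\Psi=\Phi*\Om=\psi e_r,\qquad u[\eta]=(-\pd_z\Psi,\nb'\cdot\Psi).
\]
Then $u=u[\eta]=(u_re_r,u_z)$ is divergence free, and
\[
u_r=-\pd_z\psi,\qquad u_z=r^{2-d}\pd_r(r^{d-2}\psi),\qquad\pd_zu_r-\pd_ru_z=\om .
\]
For $d=3$ it is the axisymmetric field without swirl whose azimuthal vorticity is $r\eta$. For $d=2$ it is a field whose vorticity is odd in $x_1$. Since $\Om$ is odd in $x'$, we have $\Psi=O(|x|^{1-d})$ and $\nb\Psi=O(|x|^{-d})$.

Define the impulse, the energy, and an exponent by
\[
I(\eta)=\int r|\om|\,dx,\qquad E(\eta)=\int|u[\eta]|^2\,dx,\qquad\be=\frac{d-1}{2d-1}\in\Big\{\frac13,\frac25\Big\}.
\]
Integration by parts gives
\begin{gather}
\int u[\eta_1]\cdot u[\eta_2]=\int\nb\Psi_1:\nb\Psi_2=\int\psi_1\om_2,\label{eq.bilinear}\\
\|\nb u[\eta]\|_{L^2}^2=\int r^{2d-4}\eta^2\le\|\eta\|_{L^\infty}\big(\|\eta\|_{L^1}+I(\eta)\big).\label{ineq.enstrophy}
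\end{gather}
The first bound below is of the type found in \cite{FS}. We need it in a form which does not involve $\|\eta\|_{L^1}$.

\begin{lemma}\label{lem.BS}
Let $\eta\in\cX$, $u=u[\eta]$ and $I=I(\eta)$. Then
\begin{equation}\label{ineq.BS}
\|u\|_{L^\infty}\le C\|\eta\|_{L^\infty}^{1-\be}I^\be,\qquad E(\eta)\le C\|\eta\|_{L^\infty}^{1-\be}I^{1+\be}.
\end{equation}
If $\|\eta\|_{L^\infty}\le1$ and $I\le2$, then
\begin{equation}\label{ineq.weighted}
\|\Psi\|_{L^\infty}+\int r|u|^2\,dx\le C .
\end{equation}
If $\eta$ vanishes for $z\notin\Sigma\subset\R$, and $\cO=\{x:\operatorname{dist}(z,\Sigma)\ge D\}$ with $D>0$, then
\begin{equation}\label{ineq.far}
\|\nb^k\Psi\|_{L^\infty(\cO)}\le C_kID^{1-d-k}\quad(k\ge0),\qquad\|u\|_{L^2(\cO)}\le CID^{-d/2}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Om$ is odd in $x'$, for a kernel $H$ which is smooth at the points involved,
\begin{equation}\label{eq.odd}
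H*\Om(x)=-\frac12\int_{-1}^1\!\int\big(y'\cdot\nb'H\big)(x'-sy',z-y_d)\,\Om(y)\,dy\,ds .
\end{equation}
Taking $H=\nb^k\Phi$ and using Minkowski's inequality gives \eqref{ineq.far}.

Assume $\|\eta\|_{L^\infty}\le1$ and $I\le2$, and let $H$ be $\Phi$ or $\nb\Phi$. The kernel $(1-\phi)H$ is Lipschitz, so by \eqref{eq.odd} its convolution with $\Om$ is bounded. The convolution with $\phi H$ is at most
\[
C\int_{B_2(x)}|x-y|^{1-d}|\om(y)|\,dy .
\]
This is bounded if $d=2$ or $r=|x'|\le4$. If $d=3$, $r>4$ and $\de\le2$, then $B_\de(x)$ has at least $cr/\de$ disjoint images under rotations about the axis, and $r/2\le|y'|\le2r$ on them. Hence $\int_{B_\de(x)}|\om|\le C\min(r\de^3,\de r^{-2})$. Summing over dyadic $\de$ bounds the integral by $Cr^{-1/2}$. Thus $\|\Psi\|_{L^\infty}+\|u\|_{L^\infty}\le C$.

The first bound in \eqref{ineq.BS} follows by rescaling amplitude and length. The formula for $u_z$ gives $|\psi|\le r\|u\|_{L^\infty}$, so $E(\eta)\le I\|u\|_{L^\infty}$ by \eqref{eq.bilinear}. This is the second bound. Finally, since $\psi=0$ for $r=0$, integration by parts gives
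\[
\int r|u|^2=\int r\psi\om-\int\psi u_z=\int r\psi\om-\frac{d-2}2\int\frac{\psi^2}r\le I\|\Psi\|_{L^\infty}.\qedhere
\]
\end{proof}

Let $S\in(0,\infty)$ be the best constant in
\begin{equation}\label{ineq.sharp}
E(\eta)\le S\,\|\eta\|_{L^\infty}^{1-\be}I(\eta)^{1+\be},\qquad0\le\eta\in\cX .
\end{equation}
We will not need to know that it is attained. For a function $\chi=\chi(z)$ let
\[
Q_\chi(u)=\int\Big(\chi'\big((d-1)u_z^2-u_r^2\big)-\chi''\,r\,u_ru_z\Big)\,dx .
\]

\begin{lemma}\label{lem.concentration}
There is a universal $\ka\in(0,\frac1{24}]$ such that for every $m\ge1$ there are $\La\ge1$ and $c_m>0$ with the following property. Assume that $\eta\in\cX$, $I=I(\eta)$ and $E=E(\eta)$ satisfy
\begin{equation}\label{cond.max}
0\le\eta\le1,\qquad\|\eta\|_{L^1}\le m,\qquad1\le I\le2,\qquad E\ge(1-\ka)SI^{1+\be}.
\end{equation}
Let $u=u[\eta]$, and let $Z$ be the unique number for which
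\begin{equation}\label{def.Z}
\int\chi(z)\,r\om\,dx=0,\qquad\text{where}\quad\chi(z)=\La\tanh\frac{z-Z}\La .
\end{equation}
Then:
\begin{enumerate}
\item[(a)] $\int_{B_\La(Ze_d)}r\om\,dx\ge c_m$,
\item[(b)] $|u|\le S/20$ for $z\ge Z+\La$,
\item[(c)] $I/2\le\int\chi'r\om\,dx\le I$ and $SI/5\le Q_\chi(u)\le3SI$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\theta\in(0,\frac1{10}]$ be a small universal constant, fixed at the end. Choose $\ka\in(0,\frac1{24}]$ with $\theta^{1+\be}+(1-\theta)^{1+\be}\le1-2\ka$. Constants denoted by $C$ do not depend on $\theta$ or $m$.

\emph{Step 1. Concentration.} Choose $a<b$ with $\int_{z<a}r\om=\int_{z>b}r\om=\theta I$. For $q\in[a,b]$ let $\eta_+=\eta1_{z>q}$ and $\eta_-=\eta-\eta_+$. By \eqref{ineq.sharp} and convexity,
\[
E(\eta_+)+E(\eta_-)\le(1-2\ka)SI^{1+\be}.
\]
By \eqref{cond.max} and \eqref{eq.bilinear}, the interaction term satisfies $2\int\psi_-\om_+\ge\ka S$. For $\ell\ge1$ we cover $\{z>q\}$ by $B_{2\ell}(qe_d)$, $\{r\ge\ell\}$ and $\{z\ge q+\ell\}$. We use \eqref{ineq.weighted} on the first two sets and \eqref{ineq.far} on the third. Since $\|\om\|_{L^1}\le m+2$, we get
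\[
\ka S\le C\int_{B_{2\ell}(qe_d)}\om+\frac C\ell+\frac{C(m+2)}{\ell^{d-1}} .
\]
So, for a suitable $\ell$ depending on $m$ and $\theta$,
\begin{equation}\label{ineq.lump}
\int_{B_{2\ell}(qe_d)}\om\,dx\ge\frac{\ka S}{2C}\qquad\text{for all }q\in[a,b].
\end{equation}
As $\|\om\|_{L^1}\le m+2$, this forces $b-a\le\ell'$, where $\ell'$ depends only on $m$ and $\theta$.

Let $D=1/\theta$ and $\cO=\{x:z\notin[a-D,b+D]\}$. Apply \eqref{ineq.far} to $\eta1_{a\le z\le b}$, and \eqref{ineq.BS} to the rest of $\eta$, which has impulse $2\theta I$. This gives
\begin{equation}\label{ineq.outside}
\|u\|_{L^\infty(\cO)}+\|u\|_{L^2(\cO)}\le C\theta^\be .
\end{equation}

\emph{Step 2. Location of $Z$.} Take $\La=(\ell'+2D+2\ell)/\theta$, and let $h=\chi/\La$. Then $|h|\le1$, and $h$ varies by at most $\theta$ on $[a-D,b+D]$. By \eqref{def.Z}, the mean of $h$ over $\{a\le z\le b\}$ with respect to $r\om\,dx$ is at most $2\theta/(1-2\theta)\le3\theta$ in absolute value. Hence
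\[
|h|\le4\theta<\tanh\tfrac12\quad\text{on }[a-D,b+D],
\]
and this interval lies in $(Z-\La/2,Z+\La/2)$. Thus \eqref{ineq.outside} gives (b) if $\theta$ is small. Also $B_{2\ell}(ae_d)\subset B_\La(Ze_d)$. Since $\om\le1$ for $r\le1$, the set $\{r<\de\}$ contributes at most $C\ell\de$ to \eqref{ineq.lump} when $\de\le1$, and (a) follows by taking $\de$ small. As $\chi'=1-h^2$,
\[
I\ge\int\chi'r\om\ge(1-16\theta^2)(1-2\theta)I\ge I/2 .
\]

\emph{Step 3. The quadratic form.} Let $P=\int u_r^2=\int|\pd_z\Psi|^2$. We compare $\eta$ with $\tilde\eta(r,z)=\eta(r,z/2)$, which has impulse $2I$. Let $\tilde\Om$ be the field associated with $\tilde\eta$, and let $\Theta(x',z)=\Psi(x',z/2)$. Then $\int\Theta\cdot\tilde\Om=2E$ and $\|\nb\Theta\|_{L^2}^2=2(E-\frac34P)$. By the Cauchy-Schwarz inequality, \eqref{ineq.sharp} and \eqref{cond.max},
\[
4E^2\le\|\nb\Theta\|_{L^2}^2E(\tilde\eta)\le2\Big(E-\frac34P\Big)\frac{2^{1+\be}E}{1-\ka}.
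\]
Since $2^{-\be}\ge\frac34$, this gives $P\le(\frac13+\ka)E\le\frac38E$. Therefore $Q:=\int((d-1)u_z^2-u_r^2)$ satisfies
\[
\frac{23}{96}SI\le\frac E4\le Q\le2E\le\frac83SI .
\]
Using $|\chi''|\le1/\La\le\theta$, \eqref{ineq.weighted} and \eqref{ineq.outside},
\[
|Q_\chi(u)-Q|\le2\int h^2|u|^2+\theta\int r|u|^2\le C\theta^{2\be}.
\]
This is at most $S/30$ if $\theta$ is small, and (c) follows.
\end{proof}

Let $\cX_0$ be the set of non-negative functions $\eta(r,z)$ which are smooth and compactly supported in $\{r>0\}$. Any $\eta\in\cX$ with $0\le\eta\le1$ can be approximated in $L^1(r^{d-1}dx)$ by elements of $\cX_0$ bounded by $1$, and then the energies converge by \eqref{ineq.BS}. The ratio $E/I^{1+\be}$ is invariant under dilations. We can therefore fix, once and for all,
\begin{equation}\label{def.profile}
\eta_*\in\cX_0,\qquad\eta_*\le1,\qquad I(\eta_*)=1,\qquad E(\eta_*)\ge(1-\ka/3)S .
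\end{equation}
Let $u_*=u[\eta_*]$, and let $B_{\rho_*}$ contain the support of $\eta_*$. From now on $m=1+\|\eta_*\|_{L^1}$, so that $\La$ and $c_m$ are universal constants.

\section{Fast vortex rings in a viscous fluid}\label{sec.dynamic}

We recall some classical facts; for $d=3$ see \cite{Lad,UY,LMNP,FS,GS1}. If $\eta_0\in\cX_0$, then \eqref{eq.NSE} with data $u[\eta_0]$ has a global smooth solution $U$, which we call the solution \emph{generated by} $\eta_0$. For all $k$ and $T$ it belongs to $C([0,T];H^k)$ and depends continuously on the data in this space. It is a bounded Leray-Hopf solution and a local energy solution, and it satisfies the energy equality. Moreover $U(t)=u[\eta(t)]$, where
\begin{equation}\label{eq.eta}
\mathcal L_U\eta:=\pd_t\eta+U\cdot\nb\eta-\pd_z^2\eta-\pd_r^2\eta-\frac{3(d-2)}r\pd_r\eta=0\qquad\text{for }r>0 .
\end{equation}
On $r=0$ we have $\eta=0$ if $d=2$ and $\pd_r\eta=0$ if $d=3$. The vorticity solves a linear parabolic system whose coefficients are bounded with all derivatives. So $\Om(t)$ is a Schwartz function, and $\eta$ and $\nb\eta$ decay rapidly, uniformly on bounded time intervals.

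For $d=3$ the diffusion operator in \eqref{eq.eta} is the Laplacian of $\R^5$. In both dimensions the linear operator $\mathcal L_U$, with the above boundary condition, obeys the comparison principle, and
\begin{equation}\label{ineq.contraction}
\|\xi(t)\|_{L^q}\le\|\xi(0)\|_{L^q}+\int_0^t\|\mathcal L_U\xi\|_{L^q}\,ds,\qquad q=1,\infty .
\end{equation}
In particular $\eta\ge0$.

We also need a virial identity. With $f=U\cdot\nb U=(f',f_z)$ we have $\pd_t\Om-\Delta\Om=\nb'f_z-\pd_zf'$. Let $\chi(z)$ be smooth and bounded together with its derivatives, and test this equation with $\chi(z)x'$. The right side gives $-\int f\cdot W=\int U_iU_j\pd_jW_i$, where $W=(-\chi'x',(d-1)\chi)$. There are no boundary terms, because $\nb^kU=O(|x|^{-d-k})$. Hence
\begin{equation}\label{eq.virial}
\frac d{dt}\int\chi\,r\om\,dx=Q_\chi(U)+\int\chi''\,r\om\,dx .
\end{equation}
Taking $\chi=1$ shows that $I(\eta(t))$ is constant.

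The following lemma adds to a given flow a ring which reaches the origin at a prescribed time $\tau$, and which is not felt there up to a prescribed earlier time $\si$.

\begin{lemma}\label{lem.ring}
There are universal constants $T_0,c_0,C_0>0$ and $\rho\ge1$ such that the following holds. Let $V$ be generated by $\zeta_0\in\cX_0$, let $0\le\si<\tau\le T_0$, and let $\e>0$. For every sufficiently large $\Ga$ there is $s\ge c_0\Ga\tau$ such that the solution $U$ generated by
\[
\eta_0=\zeta_0+\Ga\eta_*(\cdot+se_d)
\]
satisfies
\begin{gather}
\int_0^\tau\!\!\int_{B_\rho}|U|^2\,dx\,dt\ge c_0\Ga,\label{ring.arrival}\\
\|U(t)-V(t)\|_{H^1}\le C_0\Ga\qquad\text{for }0\le t\le T_0,\label{ring.size}
\end{gather}
and, whenever $0\le t\le\si$ and $1\le R\le c_0\Ga(\tau-t)$,
\begin{equation}\label{ring.quiet}
\|U(t)-V(t)\|_{L^\infty(B_R)}+R^{-1}\|U(t)-V(t)\|_{H^1(B_R)}\le\e .
\end{equation}
\end{lemma}

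\begin{proof}
We look for $s$ in the interval $[S\Ga\tau/20,\,8S\Ga\tau]$. Statements made for large $\Ga$ hold uniformly for such $s$.

\emph{Step 1. The ring stays almost maximal.} For large $\Ga$ the two terms in $\eta_0$ have disjoint supports, and $\zeta_0\le\Ga$. By \eqref{ineq.contraction} and the conservation of impulse, for all $t\ge0$,
\[
0\le\eta/\Ga\le1,\qquad\|\eta/\Ga\|_{L^1}\le m,\qquad I(\eta/\Ga)=1+I(\zeta_0)/\Ga\le2 .
\]
By \eqref{ineq.BS} and \eqref{ineq.enstrophy}, $\|U\|_{L^2}\le C\Ga$ and $\|\nb U\|_{L^2}^2\le(m+2)\Ga^2$. This proves \eqref{ring.size} for large $\Ga$. The energy equality and \eqref{def.profile} give
\[
E(\eta(t)/\Ga)\ge(1-\ka/3)S-o(1)-2(m+2)t
\]
as $\Ga\to\infty$. Let $T_0=\ka S/(6(m+2))$. Then, for large $\Ga$, $\eta(t)/\Ga$ satisfies \eqref{cond.max} for all $t\in[0,T_0]$.

\emph{Step 2. Speed and choice of $s$.} Define $Z(t)$ by \eqref{def.Z}. By the implicit function theorem and \eqref{eq.virial}, $Z$ is $C^1$ and
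\[
\dot Z\int\chi'r\om\,dx=Q_\chi(U)+\int\chi''r\om\,dx .
\]
With $I=I(\eta)$, Lemma \ref{lem.concentration}(c) shows that $Q_\chi(U)$ lies between $S\Ga I/5$ and $3S\Ga I$, and that the integral on the left lies between $I/2$ and $I$. The last integral is at most $I$ in absolute value. So, for large $\Ga$,
\begin{equation}\label{ineq.speed}
S\Ga/10\le\dot Z\le7S\Ga\qquad\text{on }[0,T_0].
\end{equation}
Since $I(\zeta_0)<c_m\Ga$, Lemma \ref{lem.concentration}(a) shows that $B_\La(Z(0)e_d)$ meets the support of $\eta_*(\cdot+se_d)$. Hence
\begin{equation}\label{ineq.start}
|Z(0)+s|\le\La+\rho_* .
\end{equation}
It follows that $Z(\tau)>0$ for $s=S\Ga\tau/20$, and $Z(\tau)<0$ for $s=8S\Ga\tau$.

The number $Z(\tau)$ has the sign of $\int\tanh(z/\La)\,r\om(\tau)\,dx$. The non-negative function $r\om(\tau)$ depends continuously on $s$ at each point, and its integral is independent of $s$. By Scheff\'e's lemma it depends continuously on $s$ in $L^1$. We can therefore fix $s$ so that
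\[
Z(\tau)=0 .
\]

\emph{Step 3. Arrival.} Let $\rho=4\La$. For $\tau-\La/(7S\Ga)\le t\le\tau$ we have $|Z(t)|\le\La$. By Lemma \ref{lem.concentration}(a) and an integration by parts,
\[
c_m\Ga\le\int\phi_{2\La}\,x'\cdot\Om(t)\,dx\le C\|U(t)\|_{L^2(B_\rho)} .
\]
Squaring and integrating in time proves \eqref{ring.arrival}.

\emph{Step 4. Nothing runs ahead of the ring.} Write $\eta=\eta^\flat+\eta^\sharp$, where $\eta^\flat$ and $\eta^\sharp$ solve the linear equation \eqref{eq.eta} with data $\zeta_0$ and $\Ga\eta_*(\cdot+se_d)$, respectively. Both lie between $0$ and $\eta$. Let $L=\La+2\rho_*$. We claim that, for $t\le T_0$,
\begin{equation}\label{ineq.barrier}
\eta^\sharp\le b:=\Ga e^{Z(t)+L-z}.
\end{equation}
This is clear for $z\le Z(t)+L$. In the region $z>Z(t)+L$, $\eta^\sharp$ vanishes initially by \eqref{ineq.start}. There, Lemma \ref{lem.concentration}(b) and \eqref{ineq.speed} give
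\[
\mathcal L_Ub=(\dot Z-U_z-1)\,b\ge(S\Ga/20-1)\,b\ge0 .
\]
So \eqref{ineq.barrier} follows from the comparison principle.

In the rest of the proof $0\le t\le\si$, and the constants $c,C$ may depend on $V$, $\si$ and $\tau$, but not on $\Ga$. Let
\[
D=D(t)=S\Ga(\tau-t)/30 .
\]
Then $c\Ga\le D\le C\Ga$, and $Z(t)\le-3D$ by \eqref{ineq.speed}. Split $\eta^\sharp$ at $z=-2D$. By \eqref{ineq.barrier}, the upper part is bounded by $C\Ga e^{-D}$. By \eqref{ineq.BS} and \eqref{ineq.enstrophy}, its velocity is $O(e^{-c\Ga})$ in $L^\infty\cap H^1$. To the lower part, whose impulse is at most $2\Ga$, we apply \eqref{ineq.far}. For $U^\sharp=u[\eta^\sharp]$ this yields
\begin{equation}\label{ineq.new}
\|U^\sharp\|_{L^\infty(\{z\ge-D\})}\le C\Ga^{1-d},\qquad\|\nb U^\sharp\|_{L^2(B_D)}\le C\Ga^{-d/2}.
\end{equation}
For $z<-D$ we have $|x|\ge c\Ga$, and $|U^\sharp|\le C\Ga$ by \eqref{ineq.BS}. Therefore
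\begin{equation}\label{ineq.new2}
|U^\sharp(x,t)|\le C\Ga^{1-d}(1+|x|)^d\qquad\text{on }\R^d .
\end{equation}

\emph{Step 5. The old flow is undisturbed.} Write $V=u[\zeta]$ and $\xi=\eta^\flat-\zeta$. Then
\[
U-V=u[\xi]+U^\sharp,\qquad\mathcal L_U\xi=-(U-V)\cdot\nb\zeta,\qquad\xi(0)=0 .
\]
Let $Y(t)=\|\xi(t)\|_{L^1}+\|\xi(t)\|_{L^\infty}$. Using $|y|\le|x|+|x-y|$ when $d=3$,
\[
|u[\xi](x)|\le C\int|x-y|^{1-d}|y|^{d-2}|\xi(y)|\,dy\le C(1+|x|)\,Y .
\]
Since $\nb\zeta$ decays rapidly, \eqref{ineq.contraction} and \eqref{ineq.new2} give $Y(t)\le C\int_0^t(Y+\Ga^{1-d})\,dt'$. By Gronwall's inequality, $Y\le C\Ga^{1-d}$ on $[0,\si]$. Also $I(\xi)\le3\Ga$. From \eqref{ineq.BS} we obtain
\[
\|u[\xi]\|_{L^\infty}\le C\Ga^{-\mu},\qquad\mu=\tfrac13\ \text{ if }d=2,\qquad\mu=\tfrac45\ \text{ if }d=3 .
\]
The quantity $\|\nb u[\xi]\|_{L^2}^2=\int r^{2d-4}\xi^2$ is at most $Y^2$ if $d=2$, and at most $YI(\xi)$ if $d=3$. In both cases it is $O(\Ga^{-1})$. Together with \eqref{ineq.new}, this shows that for $1\le R\le D$,
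\[
\|U-V\|_{L^\infty(B_R)}\le C\Ga^{-\mu},\qquad R^{-1}\|U-V\|_{H^1(B_R)}\le C\Ga^{d/2-1-\mu}+C\Ga^{-1/2}.
\]
Since $\mu>d/2-1$, \eqref{ring.quiet} holds for large $\Ga$, provided $c_0\le S/30$.
\end{proof}

\section{Blow-up and non-existence}\label{sec.proofs}

Both theorems come from one construction. Let sequences $0\le\si_n<\tau_n\le T_0$, $n\ge1$, be given. Let
\[
\mathcal T_n=\{jT_0/n!\,:\,1\le j\le n!\}.
\]
Starting from $U^0=0$ and $\Ga_0=1$, we define solutions $U^n$ and numbers $\Ga_n$, $s_n$, $\de_n$ inductively. At step $n$ put
\[
L_n=\max(n+\rho,\,1/\de_1,\dots,1/\de_{n-1}).
\]
Let $U^n$ and $s_n$ be given by Lemma \ref{lem.ring} with $V=U^{n-1}$, $(\si,\tau)=(\si_n,\tau_n)$ and $\e=2^{-n}L_n^{-2}$. Here $\Ga=\Ga_n$ may be any number which is large enough for that lemma and satisfies
\begin{equation}\label{cond.Gamma}
\Ga_n\ge2\Ga_{n-1},\qquad c_0\Ga_n(\tau_n-\si_n)\ge L_n .
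\end{equation}
Then choose $\de_n>0$ so that Lemma \ref{lem.stability} holds with $V=U^n$, $A=n$, $\e=1/(n+\rho)$ and $\de=\de_n$, for each of the finitely many $T\in\mathcal T_n$.

By \eqref{ring.quiet} with $R=L_n$,
\begin{equation}\label{ineq.increment}
\|U^n-U^{n-1}\|_{L^\infty(B_{L_n}\times[0,\si_n])}\le2^{-n},\qquad\|U^n(0)-U^{n-1}(0)\|_{L^2(B_{L_n})}\le2^{-n}L_n^{-1}.
\end{equation}
Hence the limit
\begin{equation}\label{def.data}
u_0=\lim_{n\to\infty}U^n(0)=\sum_{n\ge1}\Ga_nu_*(\cdot+s_ne_d)
\end{equation}
exists locally uniformly and is divergence free. Since $s_n\ge L_n\to\infty$, all but finitely many terms are harmonic on any given ball. So $u_0\in C^\infty$.

The second bound in \eqref{ineq.increment} gives $\|u_0-U^n(0)\|_{L^2(B_{1/\de_n})}\le\de_n$. Therefore every $v\in\cN(u_0;T)$ satisfies
\begin{equation}\label{ineq.shadow}
\|v-U^n\|_{L^2(B_{n+\rho}\times(0,T'))}\le\frac1n\qquad\text{if }n\ge\|v\|_{\LE(T)},\ T'\in\mathcal T_n\text{ and }T'\le T .
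\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.blowup}]
Assume first that $T_*=T_0$. Take $\tau_n=(1-2^{-n})T_0$ for $n\ge0$, and $\si_n=\tau_{n-1}$. By \eqref{ineq.increment}, $U^n$ converges locally uniformly in $\R^d\times[0,T_0)$ to a continuous field $u$, and $|u-U^n|\le1$ on $B_\rho\times[0,\tau_n]$. By \eqref{ring.arrival},
\[
\|u\|_{L^2(B_\rho\times(0,\tau_n))}\ge(c_0\Ga_n)^{1/2}-C\to\infty .
\]
This is item 3.

Fix $k\ge0$, $t\le\tau_k$ and $R\ge1$. For $n>k$ we have $t\le\si_n$ and $\tau_n-t\ge2^{-k-1}T_0$. By \eqref{ring.quiet} and \eqref{ring.size},
\[
\|U^n(t)-U^{n-1}(t)\|_{H^1(B_R)}\le
\begin{cases}
2^{-n}R&\text{if }c_0\Ga_n2^{-k-1}T_0\ge R,\\
C_0\Ga_n&\text{otherwise.}
\end{cases}
\]
Since $\Ga_n\ge2\Ga_{n-1}$, summation gives
\begin{equation}\label{ineq.Mbound}
\|U^n(t)\|_{H^1(B_R)}\le\|U^k(t)\|_{H^1}+C2^kR\qquad\text{for all }n\ge k,
\end{equation}
with $C$ universal. The case $k=0$ shows that $\|u_0\|_M\le C$. For $k\ge1$, \eqref{ineq.Mbound} and Lemma \ref{lem.compact} show that $u\in\cN(u_0;\tau_k)$ and that $\sup_{R\ge1}R^{-2}\cE_R(u;\tau_k)<\infty$.

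Now let $v\in\cN(u_0;T)$, and let $T'<\min(T,T_0)$ be a positive rational multiple of $T_0$. Then $T'\in\mathcal T_n$ for large $n$, and \eqref{ineq.shadow} shows that $v=u$ on $(0,T')$. This proves item 2. If $T\ge T_0$, it shows that $v=u$ on $(0,T_0)$, which contradicts item 3. So $\cN(u_0;T)$ is empty in that case.

Since $u$ is a locally bounded weak solution with $\nb u\in L^2_\loc$, Serrin's theorem \cite{Serrin} shows that its spatial derivatives of all orders are locally bounded in $\R^d\times(0,T_0)$. By interpolation they are continuous. The integral in \eqref{eq.pressure} and its spatial derivatives converge uniformly on $[0,\tau_k]$ by \eqref{ineq.Mbound}. So $\nb p$, and hence $\pd_tu$, is continuous. This proves item 1.

For general $T_*$, replace $u$ by $\lambda u(\lambda x,\lambda^2t)$ with $\lambda=(T_0/T_*)^{1/2}$. This preserves local energy solutions and the finiteness of the norms involved. Since $|u_0|\le1$ on $B_1$, we have $\int_{B_R}|u_0|^2\le CR^2$ for all $R>0$. Hence $\|\lambda u_0(\lambda\,\cdot)\|_M^2\le C\lambda^{4-d}$, as required.
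\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.nonexistence}]
Take $\si_n=0$ and $\tau_n=T_0/n\in\mathcal T_n$. Since $|u_*(x)|\le C(1+|x|)^{-d}$,
\[
\Ga^2\int|u_*(x+se_d)|^2w(|x|)\,dx\le C\Ga^2w(s/2)+C\Ga^2s^{-2d}\int_{B_{s/2}}w(|x|)\,dx .
\]
Here $w(s/2)=o(s^{-2})$, and the last integral is $o(s^d)$. So, for fixed $n$, the right side tends to zero as $\Ga\to\infty$, uniformly for $s\ge c_0\Ga\tau_n$. We may thus choose $\Ga_n$ so that the $n$-th term of \eqref{def.data} has norm at most $2^{-n}$ in $L^2(w(|x|)dx)$. Then $u_0$ has norm at most one in this space, and $U^n(0)\to u_0$ in it.

Since $\tau_n\to0$, the last assertion of the theorem follows from \eqref{ring.arrival}. If $v\in\cN(u_0;T)$ for some $T>0$, then \eqref{ring.arrival} and \eqref{ineq.shadow} with $T'=\tau_n$ give
\[
(c_0\Ga_n)^{1/2}\le1+\|v\|_{L^2(B_\rho\times(0,T))}
\]
for all large $n$, which is impossible.
\end{proof}

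\begin{proof}[Proof of Corollary \ref{cor.optimal}]
Sufficiency is the content of the existence theorems in \cite{BKT} and \cite{FDJ,BKO} recalled in Section \ref{sec.intro}.

For necessity, put $R_n=c_0\Ga_n\tau_n/2\le s_n/2$. If $\limsup R^{-2}g(R)>0$, we use the construction of Theorem \ref{thm.blowup} with $T_*=T_0$, where $\tau_n\ge T_0/2$. If $\limsup R^{-2}g(R)=\infty$, we can use the times $\si_n=0$ and $\tau_n=T_0/n$ of Theorem \ref{thm.nonexistence}. In either case there is a constant $K$, independent of $n$, such that
\[
\Ga_n^2\le Kg(R_n)
\]
holds for arbitrarily large choices of $\Ga_n$. We make such a choice at each step. The $n$-th term of \eqref{def.data} has norm at most $C\Ga_nR_n^{-3/2}$ in $L^2(B_{R_n})$, and we also require this to be at most $2^{-n}$. Using \eqref{cond.Gamma} and the monotonicity of $g$,
\[
\|u_0\|_{L^2(B_R)}\le1+C\sum_{n:\,R_n<R}\Ga_n\le1+C\sqrt{Kg(R)} .
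\]
So $u_0$ has the prescribed growth. In the first case $\cN(u_0;T_0)=\emptyset$, and in the second $\cN(u_0;T)=\emptyset$ for all $T>0$.
\end{proof}

\begin{thebibliography}{99}
\small
\setlength{\itemsep}{1pt}

\bibitem{ACJ} K.~Abe, K.~Choi and I.-J.~Jeong, Stability of Lamb dipoles for odd-symmetric and non-negative initial disturbances without the finite mass condition, arXiv:2510.00539.

\bibitem{AJY} K.~Abe, I.-J.~Jeong and Y.~Yao, Stability for multiple Lamb dipoles, arXiv:2507.16474.

\bibitem{AW} K.~Abe and K.~Woo, The Kelvin--Hicks formula from the energy--Casimir principle, arXiv:2611.32919.

\bibitem{BKO} A.~Balakrishna, I.~Kukavica and W.~S.~O\.za\'nski, A unified theory of existence of suitable weak solutions to the 3D incompressible Navier-Stokes equations for non-decaying initial data, arXiv:2510.17107.

\bibitem{Basson} A.~Basson, Solutions spatialement homog\`enes adapt\'ees au sens de Caffarelli, Kohn et Nirenberg des \'equations de Navier-Stokes, Th\`ese, Universit\'e d'\'Evry, 2006.

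\bibitem{BCT} Z.~Bradshaw, M.~Chernobai and T.-P.~Tsai, Global Navier-Stokes flows in intermediate spaces, arXiv:2310.15142.

\bibitem{BK} Z.~Bradshaw and I.~Kukavica, Existence of suitable weak solutions to the Navier-Stokes equations for intermittent data, J. Math. Fluid Mech. 22 (2020).

\bibitem{BKT} Z.~Bradshaw, I.~Kukavica and T.-P.~Tsai, Existence of global weak solutions to the Navier-Stokes equations in weighted spaces, Indiana Univ. Math. J. 71 (2022); arXiv:1910.06929.

\bibitem{BT1} Z.~Bradshaw and T.-P.~Tsai, Global existence, regularity, and uniqueness of infinite energy solutions to the Navier-Stokes equations, Comm. Partial Differential Equations 45 (2020); arXiv:1907.00256.

\bibitem{BT2} Z.~Bradshaw and T.-P.~Tsai, Local energy solutions to the Navier-Stokes equations in Wiener amalgam spaces, SIAM J. Math. Anal. 53 (2021).

\bibitem{CKN} L.~Caffarelli, R.~Kohn and L.~Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.

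\bibitem{Choi} K.~Choi, Stability of Hill's spherical vortex, Comm. Pure Appl. Math. 77 (2024); arXiv:2011.06808.

\bibitem{CJ} K.~Choi and I.-J.~Jeong, Filamentation near Hill's vortex, arXiv:2107.06035.

\bibitem{FS} H.~Feng and V.~\v Sver\'ak, On the Cauchy problem for axi-symmetric vortex rings, Arch. Ration. Mech. Anal. 215 (2015), 89--123.

\bibitem{FDJ} P.~G.~Fern\'andez-Dalgo and O.~Jarr\'in, Weak-strong uniqueness in weighted $L^2$ spaces and weak suitable solutions in local Morrey spaces for the MHD equations, J. Differential Equations 271 (2021); arXiv:2002.10531.

\bibitem{FDLR} P.~G.~Fern\'andez-Dalgo and P.~G.~Lemari\'e-Rieusset, Weak solutions for Navier-Stokes equations with initial data in weighted $L^2$ spaces, Arch. Ration. Mech. Anal. 237 (2020), 347--382.

\bibitem{FT} A.~Friedman and B.~Turkington, Vortex rings: existence and asymptotic estimates, Trans. Amer. Math. Soc. 268 (1981), 1--37.

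\bibitem{GS1} T.~Gallay and V.~\v Sver\'ak, Remarks on the Cauchy problem for the axisymmetric Navier-Stokes equations, Confluentes Math. 7 (2015); arXiv:1510.01036.

\bibitem{GS2} T.~Gallay and V.~\v Sver\'ak, Vanishing viscosity limit for axisymmetric vortex rings, Invent. Math. 237 (2024); arXiv:2301.01092.

\bibitem{Jarrin} O.~Jarr\'in, A remark on very weak suitable solutions and Leray solutions of the Navier-Stokes equations, arXiv:2607.03602.

\bibitem{KiSe} N.~Kikuchi and G.~Seregin, Weak solutions to the Cauchy problem for the Navier-Stokes equations satisfying the local energy inequality, Amer. Math. Soc. Transl. Ser. 2, 220 (2007), 141--164.

\bibitem{KwTs} H.~Kwon and T.-P.~Tsai, Global Navier-Stokes flows for non-decaying initial data with slowly decaying oscillation, Comm. Math. Phys. 375 (2020); arXiv:1811.03249.

\bibitem{Lad} O.~A.~Ladyzhenskaya, Unique global solvability of the three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry, Zap. Nauchn. Sem. LOMI 7 (1968), 155--177.

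\bibitem{Lamb} H.~Lamb, Hydrodynamics, 6th ed., Cambridge University Press, 1932.

\bibitem{LeiRen} Z.~Lei and X.~Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.

\bibitem{LR} P.~G.~Lemari\'e-Rieusset, Recent developments in the Navier-Stokes problem, Chapman \& Hall/CRC, 2002.

\bibitem{LMNP} S.~Leonardi, J.~M\'alek, J.~Ne\v cas and M.~Pokorn\'y, On axially symmetric flows in $\R^3$, Z. Anal. Anwendungen 18 (1999), 639--649.

\bibitem{leray} J.~Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934), 193--248.

\bibitem{Serrin} J.~Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, Arch. Rational Mech. Anal. 9 (1962), 187--195.

\bibitem{UY} M.~R.~Ukhovskii and V.~I.~Yudovich, Axially symmetric flows of ideal and viscous fluids filling the whole space, J. Appl. Math. Mech. 32 (1968), 52--61.

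\end{thebibliography}

\end{document}
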